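\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}\newcommand{\bn}{\mathbf n}\newcommand{\ba}{\mathbf a}
\newcommand{\bX}{\mathbf X}\newcommand{\bF}{\mathbf F}\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\E}{\mathcal E}\newcommand{\D}{\mathcal D}\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}\newcommand{\Hc}{\mathcal H}\newcommand{\I}{\mathcal I}
\newcommand{\dv}{\operatorname{div}}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Err}{\operatorname{Err}}
\allowdisplaybreaks

\title{Two-sided error estimates and the optimal mobility for the Cahn-Hilliard-Navier-Stokes model of two-phase incompressible flows}
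\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cahn-Hilliard-Navier-Stokes model approximates two-phase flow with surface tension by means of two artificial parameters, the interfacial width $\eps$ and the mobility $M$. We determine the exact order of the error of this approximation for matched densities and viscosities, in two and three dimensions, as long as the two-phase flow is smooth. The error in the velocity and the interface, measured against regular test functions, is at most a constant times $\min\{1,\,M+\sqrt{M\eps}+\eps^3/M\}$. Unless the area of the interface is constant in time, it is also at least a constant times this quantity. Hence the optimal mobility is $M\asymp\eps^{5/3}$ and the best attainable error is of order $\eps^{4/3}$, while the customary choices $M\asymp\eps$ and $M\asymp\eps^2$ are exactly first-order accurate. The estimates hold for every weak solution satisfying the energy inequality that starts from the exact velocity and the usual hyperbolic tangent profile.
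\end{abstract}

\section{Introduction}

Phase field methods replace the interface between two immiscible fluids by a layer of width $\eps$, so that the interface need not be tracked. For incompressible fluids of equal density the standard choice is the Cahn-Hilliard-Navier-Stokes system, or model H \cite{HH,GPV}. In most simulations both $\eps$ and the mobility $M$ are numerical parameters. The object of interest is the two-phase Navier-Stokes flow with a sharp interface and surface tension.

The discretization of this system is well developed. Convergent finite element methods were given by Feng \cite{Feng}, and linear, decoupled, energy stable schemes by Shen and Yang \cite{SY}. Li, Zheng, Shen and Liu \cite{LZSL}, whose work is our starting point, constructed decoupled schemes of formal order up to five and gave global error estimates for the first-order one. Gao, Li and Li \cite{GLL} obtained error constants that are polynomial in $1/\eps$. These results compare the numerical solution with the exact solution of the phase field model. The distance from the latter to the two-phase flow, which we call the modeling error, is not reduced by refining the time step or the mesh. It limits the accuracy of every such scheme. The basic questions are how large it is and which mobility makes it smallest.

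The answers proposed so far rest on formal expansions and on computations. Jacqmin \cite{Jac} argued for $M\propto\eps^k$ with $k$ between $1$ and $2$. The choice $k=1$ is treated by matched asymptotics in \cite{AGG}, and Magaletti et al.\ \cite{Mag} advocated $k=2$. Demont, Stoter and van Brummelen \cite{DSB} searched for the best mobility numerically, for an oscillating drop with unmatched densities and viscosities. They found a non-integer exponent, about $1.7$.

Rigorous results are few. Abels and Lengeler \cite{AL} proved convergence to varifold solutions, without a rate, when $M\gg\eps$, and gave an example of non-convergence when $M\ll\eps^3$. Abels and Marquardt \cite{AM} obtained rates for the two-dimensional Stokes/Cahn-Hilliard system with constant mobility, whose limit is a different free boundary problem. More is known when the Cahn-Hilliard equation is replaced by the Allen-Cahn equation \cite{HL,AFM,AFLM}. In particular, Abels, Fischer and Moser \cite{AFM} proved upper bounds for the distance to the classical two-phase flow.

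The purpose of this paper is to answer both questions. Set
\begin{equation}\label{R}
R=M+\sqrt{M\eps}+\frac{\eps^3}{M}.
\end{equation}
Our main contributions, stated precisely in Theorem \ref{main}, are:
\begin{itemize}
\item The modeling error, tested against regular functions, is at most $CR$. This is the square of the bound that an energy argument gives. Away from the interface the same order holds for the velocity in $L^1$.
\item The modeling error is at least $c\min\{1,R\}$ for every $M>0$, unless the area of the interface is constant in time.
\item Consequently the optimal mobility is $M\asymp\eps^{5/3}$, and no constant mobility achieves an error $o(\eps^{4/3})$. The exponent $5/3$ is close to the one observed in \cite{DSB}, although our theorem does not cover that setting.
\end{itemize}

The three terms of $R$ have the following heuristic meaning. The term $M$ is the usual diffusion across the bulk phases. The term $\eps^3/M$ is the dissipation needed to restore the profile of an interface that is being stretched. The term $\sqrt{M\eps}$ arises because curvature shifts the bulk values of the phase function by $O(\eps)$, which makes drops shrink \cite{YZF}. For $M<\eps$ this shift spreads only over a layer of width $\sqrt{M/\eps}$. Balancing the last two terms gives the exponent $5/3$.

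The relative energy that we use is due to Fischer, Laux and Simon \cite{FLS}, building on \cite{FH}, and was coupled to fluids in \cite{HL,AFM}. The idea of controlling the stretching term by the dissipation, after locating the interface as a graph, comes from \cite{AFM}. The doubling of the order follows the Aubin-Nitsche duality principle. The new ingredients are the Cahn-Hilliard form of the stretching estimate, a change of the transported variable across the diffusion layer, the use of duality in a sharp interface limit, and the lower bounds.

The paper is organized as follows. Section 2 describes the two problems. Section 3 introduces the relative energy and the dual problem. Section 4 states the main theorem and proves the upper bounds, and Section 5 proves the lower bounds.

\section{The problem description and preliminaries}

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a smooth bounded domain, let $\nu>0$, and let $W(s)=\frac14(1-s^2)^2$. We consider
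\begin{equation}\label{chns}
\begin{aligned}
&\phi_t+\bu\cdot\nabla\phi=M\Delta\mu,\qquad \mu=-\eps\Delta\phi+\eps^{-1}W'(\phi),\\
&\bu_t+\bu\cdot\nabla\bu-\nu\Delta\bu+\nabla p=\mu\nabla\phi,\qquad \dv\bu=0
\end{aligned}
\end{equation}
in $\Omega\times(0,T)$, with $\bu=0$ and homogeneous Neumann conditions for $\phi$ and $\mu$ on $\partial\Omega$. This is the model of \cite{LZSL} with mixing coefficient $\lambda=\eps$. Any other fixed ratio $\lambda/\eps$ reduces to it by rescaling time and velocity.

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and $V$ for the divergence-free fields in $H^1_0(\Omega)^d$. Put
\[
f(s)=\frac{1-s^2}{\sqrt2},\qquad \theta(y)=\tanh\frac y{\sqrt2},\qquad \sigma=\int_{-1}^1f,\qquad \ba=\sqrt\eps\,\nabla\phi,\qquad b=\frac{f(\phi)}{\sqrt\eps}.
\]
Then $W=f^2/2$, $\theta'=f(\theta)$, $\theta''=W'(\theta)$, and the mixing energy is $E(\phi)=\frac12\int_\Omega(|\ba|^2+b^2)$.

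A \emph{weak solution} has $\bu\in L^\infty(L^2)\cap L^2(V)$, $\phi\in L^\infty(H^1)\cap L^2(H^2)$ and $\mu\in L^2(H^1)$, with $\bu$ and $\phi$ weakly continuous in time. It satisfies \eqref{chns} in the usual weak sense and, for all $t$,
\begin{equation}\label{energy}
\tfrac12\|\bu(t)\|^2+E(\phi(t))+\int_0^t\big(\nu\|\nabla\bu\|^2+M\|\nabla\mu\|^2\big)\le\tfrac12\|\bu(0)\|^2+E(\phi(0)).
\end{equation}
Such solutions exist globally by Galerkin approximation; see, e.g., \cite{Feng}. We use two standard identities. Let $P\in C^{1,1}(\mathbb R)$, let $\varpi\in L^\infty(W^{1,\infty})$ with $\varpi_t\in L^2(L^\infty)$, and let $\bX$ be a Lipschitz field vanishing on $\partial\Omega$. Then
\begin{align}
\frac d{dt}(P(\phi),\varpi)&=(P(\phi),\varpi_t+\bu\cdot\nabla\varpi)-M\big(\nabla\mu,\nabla(\varpi P'(\phi))\big),\label{chain}\\
(\mu\nabla\phi,\bX)&=\int_\Omega\nabla\bX:\big(\ba\otimes\ba-\tfrac12(|\ba|^2+b^2)I\big).\label{inner}
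\end{align}

In the two-phase flow, a closed hypersurface $\Gamma=\Gamma(t)\subset\Omega$ separates $\Omega$ into $\Omega^\pm(t)$. Let $\rho$ be the signed distance to $\Gamma$, positive in $\Omega^+$. Put $\bn=\nabla\rho$ and $\chi=\sgn\rho$. Denote by $[\,\cdot\,]$ the value from $\Omega^+$ minus the value from $\Omega^-$, and by $\mathbb D$ the symmetric gradient. The velocity $\bv$ vanishes on $\partial\Omega$ and satisfies
\begin{equation}\label{sharp}
\begin{aligned}
&\bv_t+\bv\cdot\nabla\bv-\nu\Delta\bv+\nabla p_0=0,\quad\dv\bv=0&&\text{in }\Omega^\pm(t),\\
&[\bv]=0,\quad[2\nu\mathbb D\bv-p_0I]\bn=\sigma(\Delta\rho)\bn,\quad\rho_t+\bv\cdot\bn=0&&\text{on }\Gamma(t).
\end{aligned}
\end{equation}
\emph{We assume that \eqref{sharp} has a solution on $[0,T]$ for which $\Gamma(t)$ evolves smoothly and $(\bv,p_0)$ is smooth up to the boundary in each phase.} See \cite{KPW,PS} for local existence and smoothing. The phase field starts from the usual data
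\begin{equation}\label{data}
\bu(0)=\bv(0),\qquad\phi(0)=\theta(\rho(\cdot,0)/\eps).
\end{equation}

Fix $\delta>0$ so small that, for all $t$, the set $\{|\rho|\le2\delta\}$ lies in $\Omega$ and both $\rho$ and the projection $\pi$ onto $\Gamma$ are smooth there. In the tube $\T=\{|\rho|<\delta\}$ we use the coordinates $x=s+r\bn(s)$, with $s\in\Gamma$ and $r\in I_\delta=(-\delta,\delta)$. Then $dx=J\,ds\,dr$ with $J$ smooth, positive and equal to $1$ at $r=0$. With $D_t=\partial_t+\bv\cdot\nabla$ we have $\rho_t=-(\bv\cdot\bn)\circ\pi$ and $|D_t\rho|\le C|\rho|$ in $\T$.

Let $\zeta$ be smooth, even and supported in $I_\delta$, with $\zeta(0)=1$, $\zeta''(0)<0$, and $0\le\zeta<1$ elsewhere. Let $\vartheta$ be smooth, odd and nondecreasing, with $\vartheta'(0)=1$, and constant for $|r|\ge\delta$. Both are evaluated at $\rho$. Put
\[
\bxi=\zeta\bn,\qquad\kappa=-\tfrac\sigma2\dv\bxi,\qquad\eta_\bw=\bn\cdot\mathbb D\bw\,\bn .
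\]
For $\bX$ vanishing on $\partial\Omega$,
\begin{equation}\label{parts}
(\chi,\dv\bX)=-2\int_\Gamma\bX\cdot\bn,\qquad-\sigma\int_\Gamma\dv_\Gamma\bX=2\int_\Gamma\kappa\,\bX\cdot\bn .
\end{equation}
Incompressibility and the tangential stress condition give $[\nabla\bv]=0$, so $\bv(t)\in W^{2,\infty}(\Omega)$. For $\bw\in V\cap H^2$ we have $\eta_\bw=-\dv_\Gamma\bw$ on $\Gamma$, and
\begin{gather}
(\bv_t+\bv\cdot\nabla\bv-\nu\Delta\bv,\bw)=\sigma\int_\Gamma\eta_\bw=-(\chi\nabla\kappa,\bw),\label{sweak}\\
\frac d{dt}\big(\tfrac12\|\bv\|^2+\sigma|\Gamma|\big)=-\nu\|\nabla\bv\|^2 .\label{senergy}
\end{gather}

For tangential derivatives we use the vector fields $Z_{ij}=\tilde\zeta(\rho)(n_i\partial_j-n_j\partial_i)$, $i<j$, where $\tilde\zeta\in C_c^\infty(-2\delta,2\delta)$ equals $1$ on $I_\delta$. We write $Z^\alpha$ for a product of $|\alpha|$ of them. They are divergence free and tangent to the level sets of $\rho$, hence skew-adjoint on each level set. In $\T$ we have $\sum|Z_{ij}k|^2=|\nabla_\tau k|^2$, where $\nabla_\tau=\nabla-\bn\partial_n$. Therefore $\sum Z_{ij}^2=\Delta_\tau$ is the Laplace-Beltrami operator of the level sets.

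The interface computed by the phase field model is the boundary of $\{\phi>0\}$. Accordingly we define the \emph{modeling error} by
\begin{equation}\label{err}
\Err=\sup_{\|(\bF,G)\|_*\le1}\Big|\int_0^T\big[(\bu-\bv,\bF)+(\sgn\phi-\chi,G)\big]dt\Big|,
\end{equation}
where
\[
\|(\bF,G)\|_*=\sum_{|\alpha|\le6}\|Z^\alpha\bF\|_{L^\infty(\Omega\times(0,T))}+\|G\|_{L^\infty(0,T;C^6(\overline\Omega))}.
\]
Every $\bF$ that is smooth in each phase is admissible, even if it jumps across $\Gamma$. Thus $\Err$ bounds the errors in the time averages of the volume and moments of a drop and of the mean velocity over it.

Throughout, $0<\eps\le\eps_0$. The positive constants $\eps_0,c,C$ depend only on $\Omega$, $\nu$, $T$, $\delta$, the fixed cutoffs and the solution of \eqref{sharp}. They never depend on $\eps$ or $M$. Since $\eps^{4/3}=(\sqrt{M\eps})^{2/3}(\eps^3/M)^{1/3}$, we always have $R\ge\eps^{4/3}$.

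\section{The relative energy and the dual problem}

\subsection{The relative energy}
Let $\psi(s)=\frac12(3s-s^3)$ for $|s|\le1$ and $\psi(s)=\sgn s$ otherwise. With $b_+=\max\{b,0\}$ we have $\frac\sigma2\nabla\psi(\phi)=b_+\ba$. Define
\begin{gather*}
\bz=\bu-\bv,\qquad\beta=\psi(\phi)-\chi,\qquad e=\tfrac12(|\ba|^2+b^2)-b_+\ba\cdot\bxi,\\
\E=\eps^2+\tfrac12\|\bz\|^2+\int_\Omega\big(e+|\vartheta\beta|\big),\qquad\D=\nu\|\nabla\bz\|^2+M\|\nabla\mu\|^2 .
\end{gather*}
Since $2e=|\ba-b_+\bxi|^2+(b-b_+)^2+(1-|\bxi|^2)b_+^2$,
\begin{equation}\label{coer}
|\ba-b_+\bxi|^2+(b-b_+)^2+\rho^2(|\ba|^2+b^2)\le Ce\ \text{ in }\Omega,\qquad|\ba-b_+\bn|^2\le Ce\ \text{ in }\T .
\end{equation}
At $t=0$ we have $\ba=b\nabla\rho$, so $e\le C\rho^2b^2$, and both $\eps b^2$ and $|\beta|$ are at most $C\exp(-|\rho|/\eps)$. Together with \eqref{energy} this gives
\begin{equation}\label{apriori}
\E(0)\le C\eps^2,\qquad\|\ba\|+\|b\|+\E\le C\quad\text{for all }t.
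\end{equation}
As $|\beta|\le2$, we have $(\int_{I_\delta}|\beta|dr)^2\le C\int_{I_\delta}|r\beta|dr$ on each normal line. Outside $\T$ we have $\beta^2\le C|\vartheta\beta|$. Hence
\begin{equation}\label{beta}
\int_\Gamma\sup_{r\in I_\delta}|\bz|^2\le C\|\nabla\bz\|^2,\qquad\|\beta\|_{L^1}\le C\sqrt\E,\qquad\int_\Omega|\beta||\bz|\le C\sqrt\E\,\|\nabla\bz\|,
\end{equation}
where the first inequality follows from the one-dimensional Sobolev inequality and Poincar\'e's inequality.

The next lemma exploits the symmetry of the profile.

\begin{lemma}\label{odd}
(i) Let $g(s)=s-\psi(s)$ or $g=W'$, and let $\sqrt\eps\le\ell\le1$. Suppose that $|\varpi|\le1$, $|\operatorname{supp}\varpi|\le C\ell$, and $|\partial_n\varpi|\le1+|\rho|/\ell^2$ in $\T$. Then $|(g(\phi),\varpi)|\le C\sqrt{\eps\ell\E}$.

(ii) $|(\sgn\phi-\psi(\phi),\varpi)|\le C\eps\sqrt\E\,\|\varpi\|_{W^{1,\infty}}$. In particular $|(\beta(0),\varpi)|\le C\eps^2\|\varpi\|_{W^{1,\infty}}$.
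\end{lemma}

\begin{proof}
In all three cases the function $g$ in question is odd. So $\hat g(s)=\int_{-1}^s(g/f)1_{(-1,1)}$ vanishes for $|s|\ge1$, and
\[
g(\phi)=\sqrt\eps\,\tfrac gf(\phi)\,\big(b-1_{\{|\phi|<1\}}\ba\cdot\bxi\big)+\eps\,\bxi\cdot\nabla\hat g(\phi).
\]
By \eqref{coer} the bracket has $L^2$ norm at most $C\sqrt\E$. Hence
\[
|(g(\phi),\varpi)|\le C\sqrt{\eps\E}\,\big\|\varpi\tfrac gf(\phi)\big\|+\eps\int_\Omega|\dv(\varpi\bxi)|\,|\hat g(\phi)| .
\]
We have $\|f(\phi)\|\le C\sqrt\eps$ and $\|\rho f(\phi)\|\le C\sqrt{\eps\E}$. In (i), $|g/f|\le C(1+|f|)$ and $|\hat g|\le C|f|$. This gives the bound $C\sqrt{\eps\ell\E}+C\eps\sqrt{\eps\ell}\,(1+\sqrt\E/\ell^2)$, which suffices because $\eps\le\sqrt\E$ and $\eps\le\ell^2$. In (ii), $|g/f|\le C|f|$ and $|\hat g|\le Cf^2$, which gives $C(\eps\sqrt\E+\eps^2)\|\varpi\|_{W^{1,\infty}}$. Finally, $\sgn\phi(0)=\chi(0)$.
\end{proof}

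\begin{lemma}\label{star}
With $\Lambda_0=\kappa+\vartheta$, we have for all $t$
\[
\E(t)+\int_0^t\D\le C\eps^2-(\bz,\bv)(t)-(\beta,\Lambda_0)(t)+2\nu\int_0^t(\bz,\Delta\bv).
\]
\end{lemma}

\begin{proof}
By \eqref{parts}, $E(\phi)-\sigma|\Gamma|=\int_\Omega e+(\beta,\kappa)$. At $t=0$ this is $O(\eps^2)$, by \eqref{apriori} and Lemma \ref{odd}(ii). Moreover $|\vartheta\beta|=-\vartheta\beta$. Now subtract the integral of \eqref{senergy} from \eqref{energy}, and expand $\|\bu\|^2$ and $\|\nabla\bu\|^2$ around $\bv$.
\end{proof}

\subsection{The dual problem}
Define
\[
\A\bw=-\bw_t-\nu\Delta\bw-\bv\cdot\nabla\bw+\textstyle\sum_iw_i\nabla v_i,\qquad\Hc\bw=\Delta_\tau(\bw\cdot\bn)-\bw\cdot\nabla\Delta\rho\quad\text{in }\T .
\]
The adjoint of the linearization of \eqref{sharp} is
\begin{equation}\label{dual}
\A\bw+\nabla q=\bF+\chi\nabla\Lambda\ \text{ in }\Omega,\qquad D_t\Lambda=\tfrac\sigma2\Hc\bw-G\ \text{ on }\Gamma(t).
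\end{equation}
We call $(\bw,\Lambda)$ a \emph{dual pair with data} $(\bF,G)$ if it solves \eqref{dual}, if $\bw\in L^2(V\cap H^2)\cap H^1(L^2)$, if $N_0=\sup_t\|\Lambda\|_{W^{1,\infty}(\Omega)}$ is finite, and if
\begin{align*}
N(t)={}&N_0+\|\bw\|_{W^{1,\infty}(\Omega)}+\sum_{|\alpha|\le2}\|Z^\alpha\bw\|_{W^{1,\infty}(\T)}\\
&+\|D_t\Lambda\|_{L^\infty(\Omega)}+\|\partial_nD_t\Lambda\|_{L^\infty(\T)}+\|G\|_{W^{1,\infty}(\Omega)}
\end{align*}
belongs to $L^2(0,T)$.

\begin{lemma}\label{duallem}
(i) $(\bv,\Lambda_0)$ is a dual pair with data $(-2\nu\Delta\bv,0)$, and $N\le C$.

(ii) If $\|(\bF,G)\|_*\le1$, there is a dual pair with these data such that $\bw(T)=0$, $\Lambda(T)=0$ and $\|N\|_{L^2(0,T)}\le C$.
\end{lemma}

\begin{proof}
(i) The first equation follows from \eqref{sweak}, because $\sum v_i\nabla v_i$ and $\chi\nabla\vartheta=\nabla|\vartheta|$ are gradients. On $\Gamma$ we have $\Lambda_0=-\frac\sigma2\Delta\rho$ and $D_t\Delta\rho=\Delta\rho_t+\bv\cdot\nabla\Delta\rho=-\Hc\bv$. This gives the second equation. The bound on $N$ holds because each $Z^\alpha\bv$ is continuous and piecewise smooth.

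(ii) \textbf{Step 1: tangential regularity of the bulk problem.} For $1<p<\infty$ and $\mathbf f\in L^p(\Omega\times(0,T))$, the problem
\[
\A\bw+\nabla q=\mathbf f,\qquad\dv\bw=0,\qquad\bw|_{\partial\Omega}=0,\qquad\bw(T)=0
\]
has a unique solution, and the $L^p$ norms of $\bw_t$, $\nabla^2\bw$ and $\nabla q$ are at most $C\|\mathbf f\|_{L^p}$. This is the maximal regularity of the Stokes system \cite{Sol,GS}. The lower order terms have bounded coefficients and are absorbed on short time intervals.

For $Z=Z_{ij}$ let $L\bw=Z\cdot\nabla\bw-\bw\cdot\nabla Z$. This operator preserves divergence-free fields. Since $Z\rho=0$, it satisfies
\begin{equation}\label{lie}
(L\bw)\cdot\bn=Z(\bw\cdot\bn),\qquad L\nabla q=\nabla Zq-2\,\mathbb DZ\,\nabla q,\qquad L(\chi\mathbf f)=\chi L\mathbf f .
\end{equation}
The commutator of $L$ with $\A$ is a spatial differential operator of order two. By induction,
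\begin{equation}\label{comm}
\A L^\alpha\bw+\nabla Z^\alpha q=L^\alpha\mathbf f+\sum_{|\gamma|<|\alpha|}c_\gamma\,Z^\gamma(\bw,\nabla\bw,\nabla^2\bw,\nabla q),
\end{equation}
where the coefficients $c_\gamma$ and all their $Z$-derivatives are bounded.

Suppose that the $L^2$ maximal regularity estimate is known for all orders below $|\alpha|$, and that $L^\alpha\mathbf f\in L^2$. Then $L^\alpha\bw$ is an energy solution of the above problem with right-hand side in $L^2$. By uniqueness it is the strong solution. Thus, for all $k\ge0$ and $t<T$,
\begin{equation}\label{S}
\sum_{|\alpha|\le k}\int_t^T\big(\|Z^\alpha\bw\|_{H^2}^2+\|\partial_tZ^\alpha\bw\|^2+\|\nabla Z^\alpha q\|^2\big)\le C_k\sum_{|\alpha|\le k}\int_t^T\|Z^\alpha\mathbf f\|^2 .
\end{equation}

\textbf{Step 2: regularization.} For a function $\Lambda$ on $\Gamma$ let $\Lambda^e=\zeta\,\Lambda\circ\pi$. For $\tau>0$ let $S=\exp(\tau\Delta_{\Gamma(t)})$. This operator is self-adjoint, commutes with $\Delta_\Gamma$, and is bounded on each $H^k(\Gamma)$ uniformly in $\tau$. Consider
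\[
\A\bw+\nabla q=\bF+\chi\nabla(S\Lambda)^e,\qquad D_t\Lambda=S\big(\tfrac\sigma2\Hc\bw-G\big),\qquad\bw(T)=0,\quad\Lambda(T)=0 .
\]
Parametrize $\Gamma(t)$ by the flow of $\bv$, so that $D_t$ becomes $\partial_t$ on a fixed manifold with a smooth time-dependent metric. By \eqref{S} the system is a linear Volterra equation for $\Lambda$ with bounded operators. Picard iteration gives a solution $\Lambda$ that is smooth in space, and \eqref{S} holds with $k=6$.

\textbf{Step 3: a bound uniform in $\tau$.} Put
\[
\Theta=1+\|\Lambda\|_{H^5(\Gamma)}+\sum_{|\gamma|\le4}\big(\|Z^\gamma\bw\|_{H^2}+\|\nabla Z^\gamma q\|\big).
\]
By \eqref{S} with $k=4$,
\begin{equation}\label{Theta}
\int_t^T\Theta^2\le C+C\int_t^T\|\Lambda\|_{H^5(\Gamma)}^2 .
\end{equation}
Let $\hat\bw=(\sum_{i<j}L_{ij}^2)^3\bw\in V$. Then $\|\hat\bw\|+\|\bw\|_{H^5(\Gamma)}\le C\Theta$, and $\hat\bw\cdot\bn=\Delta_\Gamma^3(\bw\cdot\bn)$ on $\Gamma$.

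By \eqref{lie} and \eqref{comm}, the equation for $\hat\bw$ has the force $\chi\nabla(\sum Z_{ij}^2)^3(S\Lambda)^e$. Its other terms are a bounded contribution from $\bF$ and terms with at most five $Z$-derivatives of $\bw$, $\nabla\bw$, $\nabla^2\bw$, $\nabla q$ and $\chi\nabla(S\Lambda)^e$. Test this equation with $\h at\bw$, and in the terms with five derivatives move one $Z$ onto $\hat\bw$. The other terms then contribute at most $C\Theta\|\nabla\hat\bw\|$, which the viscosity absorbs. By \eqref{parts},
\[
-\frac12\frac d{dt}\|\hat\bw\|^2\le-2B+C\Theta^2,\qquad B=\int_\Gamma\Delta_\Gamma^3S\Lambda\;\Delta_\Gamma^3(\bw\cdot\bn).
\]
Testing the equation for $\Lambda$ with $\Delta_\Gamma^5\Lambda$ and with $\Lambda$ gives
\[
-\frac12\frac d{dt}\int_\Gamma|\nabla_\Gamma\Delta_\Gamma^2\Lambda|^2\le\frac\sigma2B+C\Theta^2,\qquad-\frac d{dt}\int_\Gamma\Lambda^2\le C\Theta^2 .
\]
Here the time derivatives of the metric contribute at most $C\|\Lambda\|_{H^5(\Gamma)}^2$. Add the three inequalities, the second with weight $4/\sigma$, so that $B$ cancels. Elliptic regularity on $\Gamma$, \eqref{Theta} and Gr\"onwall's lemma yield $\sup_t\|\Lambda\|_{H^5(\Gamma)}+\|\Theta\|_{L^2(0,T)}\le C$.

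\textbf{Step 4: the limit.} A weak limit as $\tau\to0$ gives a solution $(\bw,\Lambda^e)$ of \eqref{dual} with the same bounds, and $D_t\Lambda\in L^2(H^3(\Gamma))$. Step 1 with $p=4$ bounds $\bw$ in $L^4(W^{2,4})\subset L^2(W^{1,\infty})$. The embedding $H^1(I_\delta;H^2(\Gamma))\subset L^\infty(\T)$ gives $\|Z^\alpha\bw\|_{W^{1,\infty}(\T)}\le C\Theta$ for $|\alpha|\le2$. Finally,
\[
D_t(\Lambda\circ\pi)=(D_t\Lambda)\circ\pi+(\nabla_\Gamma\Lambda)\circ\pi\cdot(D_t\pi-\bv\circ\pi).
\]
Functions composed with $\pi$ are constant along normals, so this formula bounds $D_t\Lambda^e$ and $\partial_nD_t\Lambda^e$.
\end{proof}

\section{Error estimates}

Our main result is the following theorem.

\begin{theorem}\label{main}
Let $d=2,3$, and let \eqref{sharp} have a smooth solution on $[0,T]$ in the sense of Section 2. Let $0<\eps\le\eps_0$ and $M>0$, and define $R$ by \eqref{R}. Every weak solution of \eqref{chns} with the data \eqref{data} satisfies
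\begin{align}
\sup_{0\le t\le T}\E(t)+\int_0^T\D\,dt&\le CR,\label{ma}\\
\Err&\le C\min\{1,R\}.\label{mb}
\end{align}
If the area $|\Gamma(t)|$ is not constant on $[0,T]$, then both estimates are sharp:
\begin{equation}\label{mc}
\sup_{0\le t\le T}\E(t)+\int_0^T\D\,dt\ge c\min\{1,R\},\qquad\Err\ge c\min\{1,R\}.
\end{equation}
\end{theorem}

\begin{corollary}
Suppose that $|\Gamma(t)|$ is not constant. Then $\Err\ge c\eps^{4/3}$ for every $M>0$, and $\Err=O(\eps^{4/3})$ as $\eps\to0$ if and only if $M\asymp\eps^{5/3}$. For $M=M_0\eps^k$ with fixed $M_0>0$,
\[
\Err\asymp\begin{cases}\eps^k,&0\le k\le1,\\ \eps^{(k+1)/2},&1\le k\le5/3,\\ \eps^{3-k},&5/3\le k\le3.\end{cases}
\]
\end{corollary}

\begin{rem}
In \eqref{err} we may take $G=0$, $\bF=\bz/|\bz|$ where $|\rho|>2\delta$ and $\bz\ne0$, and $\bF=0$ elsewhere. Hence $\|\bu-\bv\|_{L^1(\{|\rho|>2\delta\})}\le CR$, with the norm taken in space and time. Here $\delta$ may be any sufficiently small fixed number.
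\end{rem}

The corollary is immediate from the theorem. We prove the upper bounds through three lemmas, and the lower bounds in Section 5. Fix an even smooth function $\omega_0$ with values in $[0,1]$, equal to $1$ on $[-\delta/8,\delta/8]$ and supported in $[-\delta/4,\delta/4]$.

The first lemma controls the discrepancy $\Xi=\frac12(|\ba|^2-b^2)$. The estimate \eqref{coer} alone bounds its integral only by $\sqrt\E$.

\begin{lemma}\label{disc}
For almost every $t$ and all $\eta\in W^{1,\infty}(\T)$,
\[
\Big|\int_\T\eta\,\Xi\,dx\Big|\le C\|\eta\|_{W^{1,\infty}(\T)}\big(\E+\eps^{3/2}\|\nabla\mu\|\big).
\]
\end{lemma}

\begin{proof}
Let $\|\eta\|_{W^{1,\infty}}=1$. By \eqref{coer}, $|\Xi|\le C(|b|\sqrt e+e)$, so $|\rho\,\Xi|\le Ce$. It therefore suffices to estimate $\int_\Gamma\eta(s)\int_{I_\delta}\Xi\,dr\,ds$, where $\eta(s)$ is the trace on $\Gamma$. Put
\[
m(s)=\eps^2+\int_{I_\delta}(e+|r\beta|)\,dr,\qquad\text{so that}\quad\int_\Gamma m\le C\E .
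\]
For almost every $s$,
\begin{equation}\label{line}
\int_{I_\delta}\big(\eps|\nabla_s\phi|^2+(\sqrt\eps\,\partial_r\phi-b)^2+r^2b^2\big)dr\le Cm,\qquad\int_{I_\delta}(|\ba|^2+b^2)\,dr\le C(1+m).
\end{equation}
The first bound follows from \eqref{coer}. The second follows from $|\ba|^2+b^2=2e+\sigma\zeta\partial_r\psi(\phi)$ and an integration by parts.

\textbf{Step 1: a height function and a cutoff.} Let $\Psi(y)=\max\{-1,\min\{1,2y\}\}$, and define
\[
h(s)=-\frac12\int_{I_\delta}\Psi(\phi)\,dr,\qquad Q(s)=\Big(\frac1\eps\int_{I_\delta}\Big|\phi-\theta\Big(\frac{r-h}\eps\Big)\Big|^2dr+\frac{16h^2}{\delta^2}\Big)^{1/2}.
\]
Let $\varsigma=\max\{0,\min\{1,2-Q\}\}$. Since $\phi\in H^1(\Gamma;L^2(I_\delta))$, the functions $h$, $Q$ and $\varsigma$ belong to $H^1(\Gamma)$, and
\[
\nabla_sh=-\int_{\{|\phi|<1/2\}}\nabla_s\phi\,dr,\qquad|\nabla_sQ|\le\eps^{-1/2}\|\nabla_s\phi\|_{L^2(I_\delta)}+C\eps^{-1}|\nabla_sh| .
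\]
Where $Q\le2$, Chebyshev's inequality shows that $\{r:|\phi|<1/2\}$ has length at most $C\eps$. So \eqref{line} gives
\begin{equation}\label{cut}
|h|\le\delta/2,\qquad|\nabla_sh|+\eps|\nabla_s\varsigma|\le C\sqrt m\qquad\text{a.e. on }\{Q\le2\}.
\end{equation}

\textbf{Step 2: lines with small $m$.} We claim that there is a constant $m_0>0$ with the following property. If $m(s)\le m_0$, then in the variable $y=(r-h)/\eps$ the function $\varphi=\phi-\theta(y)$ satisfies
\begin{equation}\label{good}
\|\varphi\|_{H^1(dy)}^2+h^2\le Cm,\qquad\text{and hence }\varsigma(s)=1 .
\end{equation}
For small $m_0$, the bound on $\int|r\beta|\,dr$ forces $\phi(s,\cdot)$ to change sign in $(-\delta/4,\delta/4)$. Let $h_0$ be a zero there, and first use the variable $y=(r-h_0)/\eps$. By \eqref{line}, $\phi_y=f(\phi)+Y$ with $\|Y\|_{L^2(dy)}^2\le Cm$. The difference $\varphi_0=\phi-\theta(y)$ solves
\[
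\varphi_0'=-\sqrt2\,\theta\varphi_0-\varphi_0^2/\sqrt2+Y,\qquad\varphi_0(0)=0 .
\]
Since $\theta''=-\sqrt2\,\theta\theta'$,
\[
\varphi_0(y)=\int_0^y\frac{\theta'(y)}{\theta'(y')}\Big(Y-\frac{\varphi_0^2}{\sqrt2}\Big)dy',
\]
and the kernel is at most $4\exp(-\sqrt2|y-y'|)$. On any interval containing $0$, Young's inequality for convolutions gives
\[
\|\varphi_0\|_{L^2}+\|\varphi_0\|_{L^\infty}\le C\big(\sqrt m+\|\varphi_0\|_{L^\infty}\|\varphi_0\|_{L^2}\big).
\]
Enlarging the interval continuously, we find for small $m_0$ that the left side is at most $C\sqrt m$, and that $|\varphi_0|\le1/4$. The differential equation then gives $\|\varphi_0\|_{H^1}\le C\sqrt m$.

Now $b^2\ge c/\eps$ for $|r-h_0|\le\eps$, so $h_0^2\le Cm$ by \eqref{line}. By oddness, $-\frac12\int_{I_\delta}\Psi(\theta(y))\,dr=h_0$. Also $\Psi(\phi)=\Psi(\theta(y))$ wherever $|\theta(y)|\ge3/4$. Thus $|h-h_0|\le C\eps\sqrt m$. Shifting the profile from $h_0$ to $h$ proves \eqref{good}.

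\textbf{Step 3: testing the chemical potential.} The function $K(y)=\int_{-\infty}^yy'\theta'(y')\,dy'$ is even and decays exponentially. Its derivative $k=y\theta'$ satisfies
\[
-k''+W''(\theta)k=-2\theta''.
\]
Let $K_\eps(y)=K(y)\omega_0(\eps y)$ and $k_\eps=K_\eps'$. Then $k_\eps$ is odd, and $k_\eps-k$ is exponentially small in $H^2(\mathbb R)$. With $y=(r-h(s))/\eps$, we test the equation for $\mu$ with
\[
g=J^{-1}\,\varsigma(s)\,\eta(s)\,k_\eps(y).
\]
By \eqref{cut}, $g\in H^1(\Omega)$ is supported in $\T$. Integration by parts in $r$ gives
\begin{equation}\label{mug}
|(\mu,g)|=\eps\Big|\int_\Gamma\varsigma\eta\int_{I_\delta}\partial_r\mu\,K_\eps(y)\,dr\,ds\Big|\le C\eps^{3/2}\|\nabla\mu\| .
\end{equation}
On the other hand, $(\mu,g)=\int_\Gamma\varsigma\eta\,U\,ds+\eps\int_\T\nabla_\tau\phi\cdot\nabla_\tau g$, where
\[
U(s)=\int\big(\phi_yk_\eps'+W'(\phi)k_\eps-\eps(\partial_r\log J)\,\phi_yk_\eps\big)dy .
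\]
By \eqref{cut} and $m\ge\eps^2$, we have $\|\nabla_sg\|_{L^2(I_\delta)}\le C\sqrt{m/\eps}$. So by \eqref{line} the tangential term is at most $C\int_\Gamma m\le C\E$. In view of \eqref{mug}, it remains to show that
\begin{equation}\label{match}
\Big|\varsigma U-\int_{I_\delta}\Xi\,dr\Big|\le Cm\qquad\text{a.e. on }\Gamma .
\end{equation}

If $m>m_0$, both terms are at most $C(1+m)\le Cm$, by \eqref{line} and $|W'|\le C(1+W)$. If $m\le m_0$, we insert $\phi=\theta+\varphi$ and use \eqref{good}. Exponentially small terms are $O(m)$, because $m\ge\eps^2$. Since $\int\theta'k_\eps\,dy=0$, the term of $U$ containing $J$ is $O(\eps^2+\eps\sqrt m)=O(m)$. Using $\theta''=W'(\theta)$ and $\frac12\theta'^2=W(\theta)$, we obtain
\begin{align*}
U&=\int\varphi\,\big(-k_\eps''+W''(\theta)k_\eps\big)dy+O(m)=-2\int\theta''\varphi\,dy+O(m),\\
\int_{I_\delta}\Xi\,dr&=\int\big(\theta'\varphi'-W'(\theta)\varphi\big)dy+O(m)=-2\int\theta''\varphi\,dy+O(m).
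\end{align*}
This proves \eqref{match}.
\end{proof}

We can now linearize the capillary force with a quadratic remainder.

\begin{lemma}\label{stress}
If $(\bw,\Lambda)$ is a dual pair, then for almost every $t$
\[
\Big|(\mu\nabla\phi,\bw)-\sigma\int_\Gamma\eta_\bw+\frac\sigma2(\beta,\zeta\Hc\bw)\Big|\le CN\big(\E+\eps^{3/2}\|\nabla\mu\|\big).
\]
\end{lemma}

\begin{proof}
Write $\eta=\eta_\bw$. Since $\dv\bw=0$, the function $\eta$ is minus the divergence of $\bw$ along the level sets of $\rho$. Hence $\|\eta\|_{W^{1,\infty}(\T)}\le CN$. By \eqref{inner}, $(\mu\nabla\phi,\bw)=\int_\Omega\ba\cdot\mathbb D\bw\,\ba$, and the part of this integral outside $\T$ is $O(N\E)$.

In $\T$ put $\mathbf y=\ba-b_+\bn$ and $\bX=2\,\mathbb D\bw\,\bn-\eta\bn$. Expanding both sides shows that
\[
\ba\cdot\mathbb D\bw\,\ba=b_+\ba\cdot\bX+\eta\,b_+\mathbf y\cdot\bn+\mathbf y\cdot\mathbb D\bw\,\mathbf y .
\]
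By \eqref{coer}, we have $|\mathbf y|^2\le Ce$, $\Xi=b_+\mathbf y\cdot\bn+O(e)$ and $(1-\zeta)|b_+\ba|\le Ce$. So Lemma \ref{disc} gives
\[
(\mu\nabla\phi,\bw)=-\tfrac\sigma2\big(\psi(\phi),\dv(\zeta\bX)\big)+O\big(N(\E+\eps^{3/2}\|\nabla\mu\|)\big).
\]
Since $\nabla\bn$ is symmetric and $\partial_n\bn=0$,
\[
\bX=(\bn\cdot\nabla\bw-\bw\cdot\nabla\bn)+\nabla_\tau(\bw\cdot\bn),\qquad\dv\bX=\Hc\bw,\qquad\bX\cdot\bn=\eta .
\]
Hence $\dv(\zeta\bX)=\zeta\Hc\bw+\zeta'\eta$, and $|\zeta'\eta|\le CN|\vartheta|$. It remains to write $\psi(\phi)=\chi+\beta$ and use \eqref{parts}.
\end{proof}

The next lemma is the central estimate. It shows that the error solves the linearized two-phase problem up to a quadratic remainder.

\begin{lemma}\label{master}
If $(\bw,\Lambda)$ is a dual pair with data $(\bF,G)$, then for all $t$
\begin{align*}
\Big|(\bz,\bw)(t)+(\beta,\Lambda)(t)&+\int_0^t\big[(\bz,\bF)+(\beta,G)\big]\Big|\\
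&\le CN_0\sqrt{R\,\E(t)}+C\int_0^tN\sqrt{\E+R}\,\sqrt{\E+R+\D}.
\end{align*}
\end{lemma}

\begin{proof}
\textbf{Step 1: the diffusion layer.} If $M\ge\eps$, put $\ell=1$ and $\omega\equiv1$. Otherwise put
\[
\ell=\max\{\eps^{1/3},\sqrt{M/\eps}\},\qquad\omega=\omega_0(\rho/\ell).
\]
In both cases
\begin{gather}
\ell^3\ge\eps,\qquad\eps\ell\le R,\qquad M/\ell\le R,\qquad|\operatorname{supp}\omega|\le C\ell,\qquad\|\nabla\omega\|\le C\ell^{-1/2},\label{l1}\\
|D_t\omega|\le C,\qquad|\nabla\omega|+|\partial_nD_t\omega|\le C|\rho|/\ell^2,\qquad\sqrt M\,(1-\omega)\le C\sqrt\eps\,|\rho| .\label{l2}
\end{gather}
Here we used $|D_t\rho|\le C|\rho|$, and $M\le\eps\ell^2$ when $M<\eps$.

Let $g(s)=s-\psi(s)$, so that $|g|\le C|f|$. We follow the evolution of $\psi(\phi)+\omega g(\phi)$. This quantity equals $\phi$ near $\Gamma$, where the diffusion term must not fall on the profile. It equals $\psi(\phi)$ outside the layer, where $\psi(\phi)$ is insensitive to the shift of the bulk values. By \eqref{chain} and $\frac d{dt}(\chi,\Lambda)=(\chi,D_t\Lambda)$,
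\begin{equation}\label{transport}
\frac d{dt}\big[(\beta,\Lambda)+(g(\phi),\omega\Lambda)\big]=(\beta,D_t\Lambda)+(\bz,\chi\nabla\Lambda)+T_1+T_2+T_3+T_4,
\end{equation}
where
\begin{align*}
T_1&=(\beta\bz,\nabla\Lambda),&T_2&=(g(\phi),D_t(\omega\Lambda)),\\
T_3&=(g(\phi)\bz,\nabla(\omega\Lambda)),&T_4&=-M\big(\nabla\mu,\nabla[\Lambda(\omega+(1-\omega)\psi'(\phi))]\big).
\end{align*}
By \eqref{beta}, $|T_1|\le CN\sqrt{\E\D}$. Lemma \ref{odd}(i) with \eqref{l1} and \eqref{l2} gives
\begin{equation}\label{T2}
|T_2|\le CN\sqrt{R\E},\qquad|(g(\phi),\omega\Lambda)|\le CN_0\sqrt{R\E}.
\end{equation}
By \eqref{beta}, $\|\bz\|_{L^2(\operatorname{supp}\omega)}\le C\sqrt\ell\,\|\nabla\bz\|$. Hence
\begin{align*}
|T_3|&\le CN\big\|(1+|\rho|/\ell^2)f(\phi)\big\|\sqrt\ell\,\|\nabla\bz\|\\
&\le CN\big(\sqrt{\eps\ell}+\sqrt{\eps\E/\ell^3}\big)\|\nabla\bz\|\le CN\sqrt{(\E+R)\D}.
\end{align*}
Finally, $\psi'$ is bounded and Lipschitz. The last inequality in \eqref{l2} therefore gives
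\[
|T_4|\le CN\sqrt M\|\nabla\mu\|\big(\sqrt{M/\ell}+\|\rho\,\ba\|\big)\le CN\sqrt{(\E+R)\D}.
\]

\textbf{Step 2: the momentum equation.} Test the momentum equation in \eqref{chns} with $\bw$ and subtract \eqref{sweak}:
\[
\frac d{dt}(\bz,\bw)=-(\bz,\A\bw)+(\bz\cdot\nabla\bw,\bz)+(\mu\nabla\phi,\bw)-\sigma\int_\Gamma\eta_\bw .
\]
We use Lemma \ref{stress}, together with $\eps^{3/2}\|\nabla\mu\|\le\sqrt{R\D}$ and $|(\bz\cdot\nabla\bw,\bz)|\le CN\E$. Adding \eqref{transport} and using the first equation of \eqref{dual}, we obtain
\begin{align*}
\frac d{dt}\big[(\bz,\bw)+(\beta,\Lambda)+(g(\phi),\omega\Lambda)\big]={}&-(\bz,\bF)-(\beta,G)+\big(\beta,D_t\Lambda-\tfrac\sigma2\zeta\Hc\bw+G\big)\\
&+O\big(N\sqrt{\E+R}\sqrt{\E+R+\D}\big).
\end{align*}
The function $D_t\Lambda-\frac\sigma2\zeta\Hc\bw+G$ vanishes on $\Gamma$, by \eqref{dual}. It is bounded by $CN$, and so is its normal derivative in $\T$. Its pairing with $\beta$ is therefore $O(N\E)$.

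Integrate in time. By \eqref{data}, \eqref{apriori}, \eqref{T2} and Lemma \ref{odd}(ii), the terms at time $0$ are at most $CN_0\eps\sqrt R\le CN_0\sqrt{R\,\E(t)}$. The term $(g(\phi),\omega\Lambda)(t)$ is bounded by \eqref{T2}.
\end{proof}

\begin{proof}[Proof of \eqref{ma} and \eqref{mb}]
Apply Lemma \ref{master} to the pair $(\bv,\Lambda_0)$ of Lemma \ref{duallem}(i). This bounds the right-hand side in Lemma \ref{star}:
\[
\E(t)+\int_0^t\D\le C\eps^2+C\sqrt{R\,\E(t)}+C\int_0^t\sqrt{\E+R}\,\sqrt{\E+R+\D}.
\]
Young's inequality and Gr\"onwall's lemma give \eqref{ma}.

Next let $\|(\bF,G)\|_*\le1$. Apply Lemma \ref{master} at $t=T$ to the pair of Lemma \ref{duallem}(ii). By \eqref{ma} and the Cauchy-Schwarz inequality in time,
\[
\Big|\int_0^T\big[(\bz,\bF)+(\beta,G)\big]\Big|\le CR\big(N_0+\|N\|_{L^2(0,T)}\big)\le CR .
\]
By Lemma \ref{odd}(ii), replacing $\beta$ by $\sgn\phi-\chi$ changes the left side by at most $C\eps\sqrt R\le CR$. Thus $\Err\le CR$. The bound $\Err\le C$ follows from \eqref{energy}.
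\end{proof}

\section{Lower bounds}

The three sources of error cannot cancel one another, because each of them enters the energy balance with the same sign. We make this precise by means of
\[
\I=\int_0^T\big[\E+(T-t)M\|\nabla\mu\|^2\big]dt .
\]

\begin{lemma}\label{low1}
$\I\le C(\eps^2+\Err)$.
\end{lemma}

\begin{proof}
Integrating the inequality of Lemma \ref{star} over $(0,T)$ gives
\[
\I\le C\eps^2-\int_0^T\big[(\bz,\bv-2\nu(T-t)\Delta\bv)+(\beta,\Lambda_0)\big]dt .
\]
The field $\Delta\bv$ is smooth in each phase, so these two test functions have finite norm $\|\cdot\|_*$. By Lemma \ref{odd}(ii), $\I\le C\eps^2+C\Err+C\eps\sqrt\I$, and the claim follows.
\end{proof}

\begin{lemma}\label{low2}
If $|\Gamma(t)|$ is not constant on $[0,T]$, then $\I\ge c\min\{1,R\}$.
\end{lemma}

\begin{proof}
By \eqref{coer} and \eqref{apriori}, each of
\[
b_+^2-\tfrac\sigma2\bxi\cdot\nabla\psi(\phi),\qquad\ba\otimes\ba-b_+^2\,\bxi\otimes\bxi,\qquad\tfrac12(|\ba|^2+b^2)-b_+^2
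\]
has $L^1$ norm at most $C\sqrt\E$. Using \eqref{inner}, \eqref{parts} and \eqref{beta}, we deduce that
\begin{align}
\Big|\int_\Omega\varpi b_+^2-\sigma\int_\Gamma\varpi\Big|&\le C\|\varpi\|_{W^{1,\infty}}\sqrt\E,\label{area}\\
\Big|(\mu\nabla\phi,\bX)+\sigma\int_\Gamma\dv_\Gamma\bX\Big|&\le C\|\bX\|_{W^{2,\infty}}\sqrt\E\qquad\text{if }\bX|_{\partial\Omega}=0 .\label{GT}
\end{align}
Put $A(t)=\sigma\big||\Gamma(t)|-|\Gamma(0)|\big|$. By assumption, $\int_0^TA\,dt\ge c$.

\textbf{Case I: $M\le\eps^{5/3}$.} Here $R\le3\eps^3/M$. Use \eqref{chain} with $P=\max\{f,0\}^2$ and $\varpi=1/\eps$. Since $\|\nabla\phi\|\le C\eps^{-1/2}$,
\[
\Big|\frac d{dt}\int_\Omega b_+^2\Big|\le CM\eps^{-3/2}\|\nabla\mu\| .
\]
With \eqref{area} this gives $A(t)\le C\sqrt{\E(t)}+CM\eps^{-3/2}\int_0^t\|\nabla\mu\|$. Integration over $(0,T)$ yields $c\le C(1+\sqrt{M/\eps^3})\sqrt\I$. Hence $\I\ge c\min\{1,\eps^3/M\}$.

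\textbf{Case II: $M\ge\eps$.} Here $R\le3M$. Take $\bX=\bv$ in \eqref{GT}. We have $\int_\Gamma\dv_\Gamma\bv=\frac d{dt}|\Gamma|$ and $|(\mu\nabla\phi,\bv)|=|(\phi\bv,\nabla\mu)|\le C\|\nabla\mu\|$. So $A(t)\le C\int_0^t(\sqrt\E+\|\nabla\mu\|)$. Integration over $(0,T)$ yields $c\le C(1+M^{-1/2})\sqrt\I$. Hence $\I\ge c\min\{1,M\}$.

\textbf{Case III: $\eps^{5/3}<M<\eps$.} Here $\ell=\sqrt{M/\eps}$ and $R\le3\eps\ell$. For almost every $t$ define
\[
Y=\Big(\ell\|\nabla\mu\|^2+\frac\E{\eps\ell}\Big)^{1/2},\qquad\text{so that}\quad\eps\ell\,Y^2=M\|\nabla\mu\|^2+\E .
\]
It suffices to prove $Y\ge c$. We do so by showing that the curvature forces $\mu$ to be of order one on $\Gamma$, while the mean of $\mu$ over the diffusion layer is $O(Y)$.

Lemma \ref{odd}(i), with $\varpi=1$ and layer width $1$, gives $|(\mu,1)|=\eps^{-1}|(W'(\phi),1)|\le C\sqrt{\E/\eps}$. By Poincar\'e's inequality,
\begin{equation}\label{muH1}
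\|\mu\|_{H^1}\le CY/\sqrt\ell .
\end{equation}
By \eqref{beta} and \eqref{ma},
\[
\|\phi-\chi\|\le C\|f(\phi)\|+\|\beta\|\le C(\sqrt\eps+R^{1/4})\le C\sqrt\ell .
\]
Take $\bX=\kappa\bxi$ in \eqref{GT} and use \eqref{parts} twice:
\begin{equation}\label{k2}
2\int_\Gamma\kappa^2=-(\phi,\dv(\mu\bX))+O(\sqrt\E)=2\int_\Gamma\kappa\mu+O(Y).
\end{equation}
Now let $\varpi=\omega_0(\rho/\ell)\kappa$. On each normal line, $\kappa\mu J$ differs from its value on $\Gamma$ by at most $C|r|^{1/2}\|\mu\|_{H^1(I_\delta)}$. So \eqref{muH1} gives
\[
\Big|(\mu,\varpi)-\ell\int_{\mathbb R}\omega_0\int_\Gamma\kappa\mu\Big|\le C\ell^{3/2}\|\mu\|_{H^1}\le C\ell Y .
\]
On the other hand, the equation for $\mu$, \eqref{coer}, \eqref{l2} and Lemma \ref{odd}(i) give
\begin{align*}
|(\mu,\varpi)|&\le\eps|(\nabla\phi,\nabla\varpi)|+\eps^{-1}|(W'(\phi),\varpi)|\\
&\le C\sqrt{\eps\ell}\,(1+\sqrt\E/\ell^2)+C\sqrt{\ell\E/\eps}\le C\ell Y .
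\end{align*}
In the last step we used $\eps\le\sqrt\E$ and $\eps\le\ell^2$. Thus $|\int_\Gamma\kappa\mu|\le CY$, and \eqref{k2} yields $\int_\Gamma\kappa^2\le CY$. A closed hypersurface cannot have vanishing mean curvature, so $\int_{\Gamma(t)}\kappa^2\ge c$ on $[0,T]$. Hence $Y\ge c$, and $\I\ge c\eps\ell\ge cR$.
\end{proof}

\begin{proof}[Proof of \eqref{mc}]
The first inequality follows from Lemma \ref{low2}. By Lemmas \ref{low1} and \ref{low2}, $c\min\{1,R\}\le C(\eps^2+\Err)$. Since $\min\{1,R\}\ge\eps^{4/3}$, the term $\eps^2$ is absorbed for small $\eps_0$. This completes the proof of Theorem \ref{main}.
\end{proof}

\section{Concluding remarks}

We have shown that the modeling error of the Cahn-Hilliard-Navier-Stokes system has the exact order $M+\sqrt{M\eps}+\eps^3/M$ whenever this quantity is small and the interface changes its area. The mobility should therefore be proportional to $\eps^{5/3}$, which gives an error of order $\eps^{4/3}$. Refining a convergent discretization, whatever its order, cannot remove this error.

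The result assumes equal densities and viscosities, a constant mobility and the quartic potential. It holds only while the interface stays smooth and away from the wall. The lower bound concerns the velocity and the interface together. Near the interface, the norm \eqref{err} is weak in the tangential directions; in $L^\infty(0,T;L^2(\Omega))$ we obtain only $\|\bu-\bv\|\le C\sqrt R$. We leave open whether the order $R$ also holds in that norm, and what the optimal mobility is for unmatched viscosities.

\end{document}
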